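\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\hs}{\mathcal H^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline\Omega}

\title[Vectorial free-discontinuity problems]{Strong Solutions and Singular Sets of\\ Vectorial Free-discontinuity Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider minimisers of free-discontinuity functionals whose volume integrand is smooth, nondegenerate, and of $p$-growth in the gradient, or in the symmetrised gradient, of a vector-valued map. The elliptic decay estimate on which the theorem of De Giorgi, Carriero, and Leaci rests is not available in this generality, and we do without it.

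For uniformly convex integrands we prove that the jump set is essentially closed, up to the Dirichlet boundary, in every dimension and for every $p>1$. Hence strong solutions exist. For uniformly quasiconvex integrands we prove that the closure of the jump set has Hausdorff dimension less than $n$. The argument also applies to minimisers without cracks. Their singular set has dimension less than $n$ in the quasiconvex case, with no Lipschitz assumption, and at most $n-2$ in the convex case, whatever the H\"older exponent of the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the regularity of the minimisers of
\begin{equation}\label{E}
E(u)=\int_\Om f(x,\D u)\,dx+\int_{J_u}g(x,[u],\nu_u)\,d\hs .
\end{equation}
Here $\Om\subset\R^n$ is bounded and open, $u\colon\R^n\to\R^m$ is prescribed outside $\Om$, and $\D u$ is either the approximate gradient of $u$ or its symmetric part. The jump set, the jump, and the normal are denoted by $J_u$, $[u]$, and $\nu_u$.

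In brittle fracture the two terms of \eqref{E} are the stored elastic energy and the cost of the crack. The direct method gives minimisers whose crack is only rectifiable, and might be dense. A \emph{strong solution} has a closed crack, outside which it is continuous. To obtain one it is necessary to prove that
\begin{equation}\label{closed}
\hs(\overline{J_u}\setminus J_u)=0 .
\end{equation}

\subsection{A short account of the literature}
Property \eqref{closed} was proved for the Mumford--Shah functional by De Giorgi, Carriero, and Leaci \cite{DCL}. It was extended to the Dirichlet problem in \cite{CL}, to anisotropic scalar energies in \cite{FF}, and to a class of planar vectorial energies in \cite{AFF}. For the Griffith energies
\begin{equation}\label{griffith}
f(\xi)=(\mu_0+\mathbb C\xi\cdot\xi)^{p/2}-\mu_0^{p/2},\qquad \xi\in\R^{n\times n}_{\rm sym},
\end{equation}
it is known in the interior if $n=2$ \cite{CFI1}, if $p=2$ \cite{CCI}, and if $n=3$ \cite{CCI,CFI2}. It is known up to the Dirichlet boundary if $p=2$ \cite{CC1}. See \cite{Lab} for finer properties of such cracks.

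These proofs go through a lower bound for the energy density on $J_u$. That bound is deduced from the estimate
\begin{equation}\label{decay}
\int_{B_\rho}|\D w|^p\,dx\le C\rho^{n-1+\gamma}\int_{B_1}|\D w|^p\,dx,\qquad\gamma>0,
\end{equation}
for \emph{all} Sobolev minimisers $w$ of the blown-up volume energy. For convex integrands and $n\le3$, \eqref{decay} follows from interior estimates on second derivatives. Nothing of this kind holds for general systems: in dimension five, minimisers of smooth uniformly convex integrals can be unbounded \cite{SY}. To our knowledge, \eqref{closed} has remained open for general convex vectorial energies, and for \eqref{griffith} when $p\ne2$ and $n\ge4$. For general quasiconvex energies we know of no result that excludes a dense crack.

A related question concerns the singular set of minimisers without cracks. For uniformly quasiconvex integrands this set is Lebesgue negligible \cite{Ev}. Its dimension was shown to be less than $n$ in \cite{KM2} for minimisers assumed to be Lipschitz, and the general case was left open. For convex problems that are $\alpha$-H\"older in $x$, the known bounds are $n-2\alpha$ for systems \cite{Min} and $n-\alpha$ for functionals \cite{KM1}. Almost every boundary point is known to be regular when $\alpha>1/2$ \cite{DKM,KM3}.

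\subsection{The main results: Strategy and relation to earlier work}
We assume that $f$ is $C^2$ and nondegenerate in $\xi$, and that its Hessian is uniformly continuous in the scale-invariant sense of \cite{FM}; this is condition $(f3)$ below. In $x$ we need only continuity. The surface integrand is any Borel function between two positive constants.

The first result, Theorem~\ref{T:convex}, gives \eqref{closed} for uniformly convex $f$, up to the boundary and for all $n$, $m$, and $p$. Strong solutions therefore exist (Corollary~\ref{C:strong}), in particular for \eqref{griffith} with $\mu_0>0$. The second result, Theorem~\ref{T:qc}, shows that $\overline{J_u}$ has dimension less than $n$ if $f$ is uniformly quasiconvex.

The third result, Theorem~\ref{T:sob}, concerns minimisers without cracks. It removes the Lipschitz assumption of \cite{KM2}. In the convex case it gives the bound $n-2$, and almost everywhere boundary regularity, for every $\alpha>0$. The papers on singular sets quoted above do not assume $(f3)$, and most of them allow a dependence on $u$. In the Appendix we dispense with $(f3)$ for autonomous quasiconvex integrals with $p\ge2$.

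Our starting point is the separation of volume and surface energies of Cagnetti, Dal Maso, Scardia, and Zeppieri \cite{CDSZ}. To identify the volume part of a $\Gamma$-limit they blow up, truncate the values of the function, truncate the maximal function of its derivative as in \cite{Lar}, and pass to an equi-integrable sequence by \cite{FMP}. What remains is a problem for Sobolev functions in which $g$ plays no role. We apply this procedure to minimisers, on balls where the mean strain may be arbitrarily large. The two truncation levels can be chosen so that the modified set is cut out at negligible cost, as in \cite{DCL}. For the symmetrised gradient the truncations are replaced by the theorem of \cite{CCS}.

The Sobolev minimisers obtained in the limit may be singular, so we cannot prove that the energy decays at every point. Instead we estimate the set where it does not. We first show, with the normalised excess of \cite{FM}, that there is no crack near a point where the oscillation of the strain is small compared with its size. Around every other point of low energy density, and at every small scale, the oscillation therefore controls the energy. But Sobolev minimisers oscillate little on average. Consequently the energy in the $r$-neighbourhood of these points decays like a power of $r$. This energy dominates the volume, and a dimension bound follows. The scheme recalls Federer's dimension reduction. Its particular feature is that balls are weighted by their energy, which makes a bound on the strain unnecessary.

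We do not treat degenerate integrands, such as \eqref{griffith} with $\mu_0=0$. We also leave open whether \eqref{closed} holds for quasiconvex $f$.

\subsection{Plan of the paper}
Section~\ref{S:not} contains the notation and Section~\ref{S:main} the statements. The blow-up is studied in Section~\ref{S:blow}, and the regularity criterion is proved in Section~\ref{S:eps}. Sections~\ref{S:dim} and~\ref{S:hold} complete the proofs.

\section{Preliminaries and notation}\label{S:not}

We refer to \cite{AFP} and \cite[Section 2]{DFT} for the space $GSBV^p$, to \cite{DM} for $GSBD^p$, and to \cite{Giu} for linear elliptic systems and Campanato spaces.

\begin{itemize}
\item[(a)] We fix $n\ge2$ and $1<p<\infty$. We write $B_r=B_r(0)$, $|A|$ for the Lebesgue measure of $A$, $A_r$ for its open $r$-neighbourhood, and $\Delta_av=v(\cdot+a)-v$. Hausdorff dimension is denoted by $\dim$.

\item[(b)] Two cases are treated together.

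In case (G), $\M=\R^{m\times n}$, $\pi$ is the identity, $\D u=\nabla u$, $\X(A)=GSBV^p(A,\R^m)$, and $\mathcal R$ is the space of constant maps.

In case (S), $m=n$, $\M=\R^{n\times n}_{\rm sym}$, $\pi\xi=(\xi+\xi^T)/2$, $\D u$ is the approximate symmetric gradient, $\X(A)=GSBD^p(A)$, and $\mathcal R$ is the space of infinitesimal rigid motions.

\item[(c)] $\X(A)$ is a vector space, and $\D u=\D v$ a.e.\ on $\{u=v\}$. Replacing a function of $\X(A)$ by a $W^{1,p}$ function on a ball gives a function of $\X(A)$.

\item[(d)] Let $1<q<\infty$. Korn's inequality gives $\|\nabla\varphi\|_q\le C\|\D\varphi\|_q$ for $\varphi\in W^{1,q}_0$. There is also a projection $\Pi$ onto $\mathcal R$, continuous on $L^1(B_1)$, such that for $z\in W^{1,1}(B_1,\R^m)$
\begin{equation}\label{korn}
\|z-\Pi z\|_{W^{1,q}(B_1)}\le C\|\D z\|_{L^q(B_1)},\qquad |z-\Pi z|\le C\,I(|\D z|)\ \text{ a.e.},
\end{equation}
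where $Iv(x)=\int_{B_1}|x-y|^{1-n}v(y)\,dy$; see \cite{Res}. If $z$ vanishes on a subset of measure at least $|B_1|/4$, the second estimate gives $\|\Pi z\|_\infty\le C\|\D z\|_1$. In that case \eqref{korn} holds with $\Pi z$ omitted.

\item[(e)] For $\kappa\in[0,1]$ let $V_\kappa(\xi)=(\kappa^2+|\xi|^2)^{(p-2)/4}\xi$ and $V=V_1$. Up to factors independent of $\kappa$,
\begin{equation}\label{V}
|V_\kappa(\xi)-V_\kappa(\eta)|^2\approx(\kappa+|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .
\end{equation}

\item[(f)] We set $\Phi(s)=(1+s)^{p-2}s^2$ for $s\ge0$. This function is increasing, and comparable to $s^2$ for $s\le1$ and to $s^p$ for $s\ge1$. Moreover $\Phi(\lambda s)\le\lambda^{\max\{2,p\}}\Phi(s)$ for $\lambda\ge1$, so that $\Phi(s+t)\le C(\Phi(s)+\Phi(t))$.
\end{itemize}

\section{Statement of the main results}\label{S:main}

We fix a bounded open set $\Om$ with $C^1$ boundary, a datum $u_0\in C^1(\R^n,\R^m)$, positive constants $c_1,\dots,c_4$, and a nondecreasing function $\sigma$ with $\sigma(0+)=0$.

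\begin{defn}[The integrands]
Let $f\colon\Omb\times\M\to[0,\infty)$ be of class $C^2$ in the second variable, with derivatives $Df$ and $D^2f$. We consider the following conditions, for all $x,y\in\Omb$ and $\xi,\eta\in\M$:
\begin{itemize}
\item[$(f1)$] (growth) $c_1|\xi|^p-c_2\le f(x,\xi)\le c_2(1+|\xi|)^p$;
\item[$(f2)$] (bound on the Hessian) $|D^2f(x,\xi)|\le c_2(1+|\xi|)^{p-2}$;
\item[$(f3)$] (continuity of the Hessian) if $|\eta|\le(1+|\xi|)/2$, then
$$|D^2f(x,\xi+\eta)-D^2f(x,\xi)|\le\sigma\Big(\frac{|\eta|}{1+|\xi|}\Big)(1+|\xi|)^{p-2};$$
\item[$(f4)$] (continuity in $x$) $|f(x,\xi)-f(y,\xi)|\le\sigma(|x-y|)(1+|\xi|)^p$;
\item[$(f5)$] (uniform quasiconvexity) for every $\varphi\in C_c^\infty(\R^n,\R^m)$,
$$\int\big(f(x,\xi+\D\varphi(z))-f(x,\xi)\big)\,dz\ge c_1\int(1+|\xi|+|\D\varphi|)^{p-2}|\D\varphi|^2\,dz;$$
\item[$(f6)$] (uniform convexity) $D^2f(x,\xi)\eta\cdot\eta\ge c_1(1+|\xi|)^{p-2}|\eta|^2$.
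\end{itemize}
The surface integrand is a Borel function with $c_3\le g\le c_4$ and $g(x,\zeta,\nu)=g(x,-\zeta,-\nu)$.
\end{defn}

\begin{rem}\label{R:f}
Condition $(f6)$ implies $(f5)$, with another constant. From $(f1)$ and $(f2)$ we get $|Df|\le C(1+|\xi|)^{p-1}$. Condition $(f3)$ holds if $|D^3f|\le C(1+|\xi|)^{p-3}$. Thus \eqref{griffith}, with $\mu_0>0$ and $\mathbb C$ positive definite, satisfies all six conditions. The polyconvex function $(1+|\xi|^2)^n+\lambda(\det\xi-1)^2$, $\lambda>0$, satisfies $(f1)$--$(f5)$ with $p=2n$.

Up to a change of the constants and of $\sigma$, the conditions are preserved when $f(x,\xi)$ is replaced by $f(x,\xi+\D u_0(x))$. In case (G) they are also preserved by $C^1$ changes of variables.
\end{rem}

A function $u$ is \emph{admissible} if $u=u_0$ a.e.\ outside $\Om$ and $u\in\X(B)$ for a ball $B\supset\Omb$. Then $J_u\subset\Omb$, and $J_u$ includes the part of $\partial\Om$ where the datum is not attained. A \emph{minimiser} minimises \eqref{E} among admissible functions. A closed set $\Sigma\subset\Omb$ is \emph{exceptional} for $u$ if $u$ is continuous and of class $W^{1,p}_{\rm loc}$ in $\R^n\setminus\Sigma$. Such a set contains $\overline{J_u}$.

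\begin{thm}[Essential closedness]\label{T:convex}
Assume $(f1)$--$(f6)$. Every minimiser $u$ has an exceptional set $\Sigma$ with $\hs(\Sigma\setminus J_u)=0$. Moreover, the points $x\in\Sigma$ at which
\begin{equation}\label{zero}
\lim_{r\to0+}r^{1-n}\Big(\int_{B_r(x)}|\D u|^p\,dy+\hs(J_u\cap B_r(x))\Big)=0
\end{equation}
form a set of dimension at most $n-2$.
\end{thm}

\begin{thm}[Quasiconvex integrands]\label{T:qc}
Assume $(f1)$--$(f5)$. Every minimiser has an exceptional set $\Sigma$ with $\dim\Sigma<n$.
\end{thm}

We say that the data are \emph{$\alpha$-H\"older}, $0<\alpha\le1$, if $\partial\Om$ and $u_0$ are of class $C^{1,\alpha}$ and $(f4)$ holds with $C|x-y|^\alpha$ in place of $\sigma(|x-y|)$.

\begin{thm}[Continuity of the gradient]\label{T:hold}
If the data are $\alpha$-H\"older, the set $\Sigma$ in Theorems~\ref{T:convex} and~\ref{T:qc} can be chosen so that $u\in C^{1,\alpha/3}_{\rm loc}(\Om\setminus\Sigma)$. In case (G) one can have $u\in C^{1,\alpha/3}_{\rm loc}(\Omb\setminus\Sigma)$.
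\end{thm}

\begin{thm}[Minimisers without cracks]\label{T:sob}
In case (G), assume $(f1)$--$(f5)$ and let the data be $\alpha$-H\"older for some $\alpha>0$. Let $u$ minimise $\int_\Om f(x,\nabla u)\,dx$ in $u_0+W^{1,p}_0(\Om,\R^m)$. Then $u\in C^{1,\alpha/3}_{\rm loc}(\Omb\setminus\Sigma)$ for a closed set $\Sigma$ with $\dim\Sigma<n$. If $(f6)$ holds, then $\dim\Sigma\le n-2$; in particular $\hs$-a.e.\ boundary point is regular.
\end{thm}

\begin{cor}[Strong solutions]\label{C:strong}
Assume $(f1)$--$(f6)$. The functional
$$\int_{\Om\setminus K}f(x,\D v)\,dx+\hs(K)$$
attains its minimum among the pairs $(K,v)$ such that $K\subset\Omb$ is closed, $v$ is continuous and $W^{1,p}_{\rm loc}$ in $\R^n\setminus K$, and $v=u_0$ outside $\Omb$. For $\alpha$-H\"older data there is a minimising pair with $v\in C^1(\Om\setminus K)$.
\end{cor}

\begin{proof}
Let $g\equiv1$. Then $E$ has a minimiser $u$, by \cite{Fri} in case (G) and by \cite{CC2} in case (S). If $(K,v)$ has finite energy, almost every line in any given direction meets $K$ in finitely many points. By slicing, $v$ is admissible, and $J_v\subset K$. So the energy of $(K,v)$ is at least $E(v)\ge E(u)$. By Theorems~\ref{T:convex} and~\ref{T:hold}, the pair $(\Sigma,u)$ has energy $E(u)$ and the required regularity.
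\end{proof}

\section{Compactness result for blow-up sequences}\label{S:blow}

We first show that a function with a small jump set agrees with a Sobolev function outside a set of much smaller volume.

\begin{lem}\label{L:trunc}
There are $C,\gamma>0$ with the following property. If $0<\theta\le1$, $v\in\X(B_1)$, $\|\D v\|_p\le1$, and $\hs(J_v)\le\theta$, then there is $z\in W^{1,p}(B_1,\R^m)$ with
$$\|\D z\|_p\le C,\qquad|\{z\ne v\}|\le C\theta^{1+\gamma}.$$
\end{lem}

\begin{proof}
In case (S) this is \cite[Theorem 4.1]{CCS}, with $\gamma=1/(n-1)$.

In case (G) we work on each component. So let $m=1$, and let $0$ be a median of $v$. We may assume that $\theta$ is small, since otherwise $z=0$ will do. Choose $q\in[1,p]$ with $q<n$ and $q^*:=nq/(n-q)>p$. Fix $a\in(1/q^*,1/p)$ and set $T=\theta^{-a}$ and $v_T=(v\wedge T)\vee(-T)\in SBV(B_1)$.

By the Poincar\'e inequality in $SBV$ \cite[Theorem 4.14]{AFP}, $v_{2T}$ agrees outside a set of measure $C\theta^{n/(n-1)}$ with a function whose $L^{q^*}$ norm is at most $C$. Hence
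$$|\{v\ne v_T\}|\le C\theta^{aq^*}+C\theta^{n/(n-1)}.$$
The jump part of $Dv_T$ has mass at most $2T\theta$. Define $\lambda$ by $\lambda^{p-1}T\theta=1$, and let $Z$ be the set where the maximal function of $|Dv_T|$ exceeds $\lambda$. The weak $L^p$ and $L^1$ estimates give
$$|Z|\le C\lambda^{-p}+CT\theta/\lambda\le C\lambda^{-p}=C\theta^{(1-a)p/(p-1)}.$$
There is a $C\lambda$-Lipschitz function $z$ equal to $v_T$ a.e.\ outside $Z$ \cite[Theorem 5.36]{AFP}. It satisfies $\|\nabla z\|_p^p\le1+C\lambda^p|Z|\le C$. The three exponents of $\theta$ above are all larger than $1$.
\end{proof}

Letting $\theta\to0$ and using \eqref{korn}, we see that $v\in W^{1,p}$ if $\hs(J_v)=0$.

From here to the end of Section~\ref{S:dim}, $f$ satisfies $(f1)$--$(f5)$ and $u$ is a fixed minimiser. By Remark~\ref{R:f} we assume $u_0=0$. On $\R^n$ we define the measure
$$\mu(A)=\int_A(1+|\D u|^p)\,dx+\hs(J_u\cap A).$$

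A ball $B_r(x)$ is \emph{admissible} if $B_r(x)\subset\Om$ (interior ball) or $x\in\partial\Om$ (boundary ball). We set $H(x)=\R^n$ for $x\in\Om$. For $x\in\partial\Om$ we set $H(x)=\{y:y\cdot\nu(x)>0\}$, where $\nu(x)$ is the inner normal.

If $H=\R^n$, let $\M(H)=\M$ and $\ell_\xi(y)=\xi y$. If $H=\{y\cdot\nu>0\}$, let $\M(H)=\{\pi(b\otimes\nu):b\in\R^m\}$ and $\ell_\xi(y)=(y\cdot\nu)^+b$ for $\xi=\pi(b\otimes\nu)$. We abbreviate $\M(x)=\M(H(x))$.

Let $\F$ be the set of pairs $(h,\kappa)$ of the form
\begin{equation}\label{F}
h(\xi)=\lim_kt_k^{-p}f(x_k,t_k\xi)\ \text{ locally uniformly},\qquad\kappa=\lim_k1/t_k,
\end{equation}
with $x_k\in\Omb$ and $t_k\ge1$. By the Arzel\`a--Ascoli Theorem, every sequence $(x_k,t_k)$ has a subsequence for which these limits exist. Moreover $h\in C^1$, $|Dh|\le C(\kappa+|\xi|)^{p-1}$, and $h$ is $C^2$ where $\kappa+|\xi|>0$. The function $h$ inherits $(f1)$--$(f3)$, $(f5)$, and $(f6)$ when this is assumed, with $\kappa+|\xi|$ in place of $1+|\xi|$.

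Given $\omega\ge0$, we call $w\in W^{1,p}(B_1,\R^m)$ an \emph{$\omega$-minimiser of $h$ in $H$} if $w=0$ a.e.\ outside $H$ and
$$\int_{B_1\cap H}h(\D w)\,dy\le\int_{B_1\cap H}h(\D w+\D\varphi)\,dy+\omega\qquad\text{for all }\varphi\in W^{1,p}_0(B_1\cap H,\R^m).$$

\begin{thm}[Separation of volume and surface terms]\label{T:blow}
Let $B_{r_k}(x_k)$ be admissible balls and let $t_k\ge1$. Assume that
$$\sup_k\frac{\mu(B_{r_k}(x_k))}{r_k^nt_k^p}<\infty,\qquad\delta_k:=r_kt_k^p\to0,$$
and set $v_k(y)=u(x_k+r_ky)/(r_kt_k)$. Then, along a subsequence, the balls are all of the same type, $H(x_k)\to H$, \eqref{F} holds, and there is a $0$-minimiser $w$ of $h$ in $H$ such that for every $\rho<1$
\begin{equation}\label{conv}
\D v_k\to\D w\ \text{ in }L^p(B_\rho),\qquad \delta_k^{-1}\hs(J_{v_k}\cap B_\rho)=\frac{\hs(J_u\cap B_{\rho r_k}(x_k))}{r_k^nt_k^p}\to0 .
\end{equation}
\end{thm}

\begin{proof}
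We pass to subsequences without mention. Let $\Om_k=(\Om-x_k)/r_k$ and $f_k(y,\xi)=t_k^{-p}f(x_k+r_ky,t_k\xi)$. These functions satisfy $(f1)$. Since $r_k\to0$, by $(f4)$ they converge to $h$, uniformly for $y\in B_1\cap\Om_k$ and bounded $\xi$.

\smallskip
\textit{Step 1: Replacement by Sobolev functions.} We have $\|\D v_k\|_{L^p(B_1)}\le C$ and $\hs(J_{v_k}\cap B_1)\le C\delta_k$. Lemma~\ref{L:trunc} gives $z_k$ with $\|\D z_k\|_p\le C$ and $|\{z_k\ne v_k\}|=o(\delta_k)$. For interior balls we subtract $\Pi z_k$ from $z_k$ and $v_k$. Then $(z_k)$ is bounded in $W^{1,p}(B_1)$.

For boundary balls $(z_k)$ is bounded by (d) of Section~\ref{S:not}, and we extend it to a bounded sequence in $W^{1,p}(\R^n)$. Take coordinates in which $H=\{y_n>0\}$. Near $\overline B_1$ we have $\Om_k=\{y_n>\gamma_k(y')\}$, with $\gamma_k\to0$ in $C^1$. The reflections $R_k(y)=(y',2\gamma_k(y')-y_n)$ preserve measure and are uniformly Lipschitz. We replace $z_k$ by $z_k-z_k\circ R_k$ in $\Om_k$ and by $0$ outside $\Om_k$. Recall that $v_k=0$ outside $\Om_k$. So, in $B_\rho$ and for large $k$, the new function differs from $v_k$ only on the old set $\{z_k\ne v_k\}$ and on its reflection.

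In both cases $z_k=0$ outside $\Om_k$, $z_k\rightharpoonup w$ in $W^{1,p}(B_1)$, and $w=0$ outside $H$. The sets $Z_k=\{z_k\ne v_k\}$ satisfy $|Z_k\cap B_\rho|=o(\delta_k)$ for every $\rho<1$. In particular $\D v_k\rightharpoonup\D w$ in $L^p(B_1)$.

\smallskip
\textit{Step 2: Upper bound.} Let $\lambda$ be a weak$^*$ limit of the measures $(1+|\D z_k|^p+|\D w|^p)\,dy$. Fix $\rho<\rho'<\rho''<1$ with $\lambda(\partial B_\rho)=0$. Fix also $\varphi\in C_c^\infty(B_\rho\cap H,\R^m)$ and a cut-off function $\chi\in C_c^\infty(B_{\rho'})$ equal to $1$ on $B_\rho$.

Let $w_k=w$ for interior balls, and $w_k(y)=w(y',y_n-\|\gamma_k\|_\infty)$ for boundary balls. Then $w_k\to w$ in $W^{1,p}(B_{\rho''})$. For large $k$ the function
$$\zeta_k=\chi(w_k+\varphi)+(1-\chi)z_k$$
vanishes outside $\Om_k$. By Fubini's Theorem there are $\rho_k\in(\rho',\rho'')$ such that $\hs(Z_k\cap\partial B_{\rho_k})=o(\delta_k)$, and such that $v_k$ and $z_k$ are approximately continuous $\hs$-a.e.\ on $\partial B_{\rho_k}$.

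We replace $v_k$ by $\zeta_k$ in $B_{\rho_k}$ and return to the original variables. The only new jumps lie in $Z_k\cap\partial B_{\rho_k}$. Dividing the minimality inequality by $r_k^nt_k^p$, we obtain
$$\int_{B_{\rho_k}\cap\Om_k}f_k(y,\D v_k)\,dy+\frac{c_3}{\delta_k}\hs(J_{v_k}\cap B_{\rho_k})\le\int_{B_{\rho_k}\cap\Om_k}f_k(y,\D\zeta_k)\,dy+\frac{c_4}{\delta_k}\hs(Z_k\cap\partial B_{\rho_k}).$$
Since $z_k-w_k\to0$ in $L^p$, the limsup of the right-hand side is at most $\int_{B_\rho\cap H}h(\D w+\D\varphi)+C\lambda(\overline B_{\rho''}\setminus B_\rho)$. Letting $\rho''\to\rho$ gives
\begin{equation}\label{up}
\limsup_k\Big(\int_{B_\rho\cap\Om_k}f_k(y,\D v_k)\,dy+\frac{c_3}{\delta_k}\hs(J_{v_k}\cap B_\rho)\Big)\le\int_{B_\rho\cap H}h(\D w+\D\varphi)\,dy .
\end{equation}

\smallskip
\textit{Step 3: Lower bound and conclusion.} Let $P(\xi)=(\kappa^2+|\xi|^2)^{p/2}$. Its first-order Taylor remainder at $\xi$ is at most $C(\kappa+|\xi|+|\eta|)^{p-2}|\eta|^2$. By $(f1)$ and $(f5)$ we can therefore fix $c,c'>0$ such that $f_k^0:=f_k-cP+c'\ge0$ and $h^0\circ\pi$ is quasiconvex, where $h^0:=h-cP+c'$.

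By \cite[Lemma 1.2]{FMP} there are $\hat z_k\rightharpoonup w$ in $W^{1,p}$ with $|\{\hat z_k\ne z_k\}|\to0$ and $|\nabla\hat z_k|^p$ equi-integrable. Let $A\subset\subset B_\rho\cap H$ be open. Equi-integrability and the lower semicontinuity of nonnegative quasiconvex integrals with $p$-growth \cite{AF} give
$$\liminf_k\int_Af_k^0(y,\D v_k)\,dy\ge\liminf_k\int_Ah^0(\D\hat z_k)\,dy\ge\int_Ah^0(\D w)\,dy .$$
Hence $\liminf_k\int_{B_\rho\cap\Om_k}f_k^0(y,\D v_k)\ge\int_{B_\rho\cap H}h^0(\D w)$. The same inequality holds for $P$, by convexity. Together with \eqref{up}, this shows that $w$ is a $0$-minimiser.

Now take $\varphi=0$ in \eqref{up}. It follows that the surface term tends to $0$ and that $\int_{B_\rho}P(\D v_k)\to\int_{B_\rho}P(\D w)$. So the pairs $(\kappa,\D v_k)$ converge weakly in $L^p(B_\rho,\R\times\M)$, and their norms converge. By uniform convexity they converge strongly.
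\end{proof}

\section{A criterion for the absence of cracks}\label{S:eps}

For $\xi\in\M$ we define the normalised excess
$$X(x,r,\xi)=\frac1{r^n}\int_{B_r(x)\cap\Om}\Phi\Big(\frac{|\D u-\xi|}{1+|\xi|}\Big)dy+\frac{\hs(J_u\cap B_r(x))}{r^n(1+|\xi|)^p}.$$
It has the following two properties:
\begin{align}
B_\rho(y)\subset B_r(x)\ &\Longrightarrow\ X(y,\rho,\xi)\le(r/\rho)^nX(x,r,\xi),\label{incl}\\
X(x,r,\xi)\le1\ &\Longrightarrow\ \mu(B_r(x))\le Cr^n(1+|\xi|)^p.\label{Xmu}
\end{align}
For $w\in W^{1,p}(B_1,\R^m)$ and $\kappa+|\xi|>0$ the corresponding quantity is
$$Y(\rho,\xi)=\frac1{\rho^n}\int_{B_\rho\cap H}\Phi\Big(\frac{|\D w-\xi|}{\kappa+|\xi|}\Big)dy .$$
In the situation of Theorem~\ref{T:blow}, \eqref{conv} gives
\begin{equation}\label{XY}
X(x_k,\rho r_k,t_k\xi_k)\to Y(\rho,\xi)\qquad\text{if }\rho<1,\ \xi_k\to\xi,\ \kappa+|\xi|>0 .
\end{equation}

The next lemma follows the blow-up method of \cite{Ev,EG}. We prove it because we need constants that are uniform in $\F$ and in $\xi$.

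\begin{lem}\label{L:sob}
There is $C_0\ge1$ such that for every $\tau\in(0,1/8)$ there is $\e_0>0$ with the following property. Let $(h,\kappa)\in\F$, $\xi\in\M(H)$, $t:=\kappa+|\xi|>0$, and $0<\e\le\e_0$. Let $w$ be an $\e^3t^p$-minimiser of $h$ in $H$ with $Y(1,\xi)\le\e^2$. Then there is $\xi'\in\M(H)$ with
$$|\xi'-\xi|\le C_0\e t,\qquad Y(\tau,\xi')\le C_0\tau^2\e^2 .$$
\end{lem}

\begin{proof}
\textit{Step 1: Caccioppoli inequality.} Let $G(\eta)=t^{-p}\big(h(\xi+t\eta)-h(\xi)-tDh(\xi)\cdot\eta\big)$. We use $(f2)$ for $|\eta|\le1/2$, the bound on $Dh$ for $|\eta|\ge1/2$, and $(f5)$, and find
\begin{equation}\label{G}
|G(\eta)|+|\eta||DG(\eta)|\le C\Phi(|\eta|),\qquad\int G(\D\varphi)\ge c_1\int\Phi(|\D\varphi|)\quad\text{for }\varphi\in W^{1,p}_0(B_1).
\end{equation}
Let $w$ be an $\omega$-minimiser and $z=(w-\ell_\xi-a)/t$, where $a\in\mathcal R$, and $a=0$ if $H$ is a half-space. Then $z$ is an $\omega t^{-p}$-minimiser of $G$ in $H$. For $\rho\le s<s'\le2\rho\le1$ let $\varphi=\chi z$, with $\chi$ a cut-off function between $B_s$ and $B_{s'}$. Then
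$$c_1\int_{B_s}\Phi(|\D z|)\le\int_{B_{s'}}G(\D\varphi)\le\int_{B_{s'}}\big(G(\D\varphi)-G(\D z)+G(\D z-\D\varphi)\big)+\omega t^{-p}.$$
The last integrand vanishes on $B_s$. Elsewhere it is at most $C\Phi(|\D z|)+C\Phi(|z|/(s'-s))$. Filling the hole and iterating \cite[Lemma 6.1]{Giu}, we obtain
\begin{equation}\label{cacc}
\int_{B_\rho}\Phi(|\D z|)\,dy\le C\int_{B_{2\rho}}\Phi(|z|/\rho)\,dy+C\omega t^{-p}.
\end{equation}

\smallskip
\textit{Step 2: Linearisation.} Fix $\tau$, and suppose that the conclusion fails for $h_k,\kappa_k,\xi_k,w_k$ and $\e_k\to0$. After rotations, which do not affect our estimates, $H$ does not depend on $k$. Let $z_k=(w_k-\ell_{\xi_k})/(\e_kt_k)$; if $H=\R^n$ we also subtract $\Pi z_k$. Put $\Phi_k(s)=\e_k^{-2}\Phi(\e_ks)$, so that $\int_{B_1}\Phi_k(|\D z_k|)\le1$.

Write $|\D z_k|=a_k+b_k$, where $b_k$ equals $|\D z_k|$ on $\{\e_k|\D z_k|>1\}$ and vanishes elsewhere. Then
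\begin{equation}\label{ab}
\|a_k\|_2\le C,\qquad\|\e_k^{1-2/p}b_k\|_p\le C,\qquad\|b_k\|_1\le C\e_k .
\end{equation}
By \eqref{korn}, a subsequence of $(z_k)$ converges weakly in $W^{1,\min\{2,p\}}(B_1)$ to some $z$. By \eqref{ab} we have $\|\D z\|_2\le C$, hence $\|z\|_{W^{1,2}}\le C$.

Let $G_k(\eta)=\e_k^{-2}G(\e_k\eta)$, where $G$ corresponds to $h_k$ and $\xi_k$. We may assume that $A_k:=D^2G_k(0)\to A$. By $(f3)$ and \eqref{G}, for every $\delta\in(0,1/2)$,
$$|DG_k(\eta)-A_k\eta|\le\sigma(\delta)|\eta|+C_\delta\e_k\Phi_k(|\eta|).$$
Hence, for $\varphi\in C_c^\infty(B_1\cap H,\R^m)$,
$$-\e_k\le\int\big(G_k(\D z_k+\D\varphi)-G_k(\D z_k)\big)\longrightarrow\int\Big(A\D z\cdot\D\varphi+\frac12A\D\varphi\cdot\D\varphi\Big).$$
Replacing $\varphi$ by its multiples we get $\int A\D z\cdot\D\varphi=0$. By \eqref{G} and Korn's inequality, this constant coefficient system satisfies the Legendre--Hadamard condition. Moreover $z=0$ outside $H$. Therefore $\|z\|_{C^2(\overline H\cap B_{1/2})}\le C$.

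Taylor's formula at $0$ now gives $\eta\in\M(H)$ and $a\in\mathcal R$, with $a=0$ if $H$ is a half-space, such that
$$|\eta|\le C,\qquad|z-\ell_\eta-a|\le C\tau^2\quad\text{in }B_{2\tau}.$$

\smallskip
\textit{Step 3: Conclusion.} The functions $\Phi_k(|z_k|)$ are equi-integrable. If $p\ge2$ this follows from the Sobolev embedding, because $z_k$ is bounded in $W^{1,2}$ and $\e_k^{1-2/p}z_k$ is bounded in $W^{1,p}$. If $p<2$, then $\Phi_k(s)\le\min\{s^2,\e_k^{p-2}s^p\}$, and \eqref{korn} gives
$$\Phi_k(|z_k|)\le C(Ia_k)^2+C\big(I(\e_k^{1-2/p}b_k)\big)^p .$$
We then use \eqref{ab} and the fact that $I$ improves integrability.

Since $z_k\to z$ in measure, it follows that $\int_{B_{1/2}}\Phi_k(|z_k-z|)\to0$. Let $\xi_k'=\xi_k+\e_kt_k\eta$, so that $(\kappa_k+|\xi_k'|)/t_k\to1$. Inequality \eqref{cacc}, with $\xi'_k$ in place of $\xi$, yields
$$\limsup_k\e_k^{-2}Y(\tau,\xi_k')\le C\tau^{-n}\limsup_k\int_{B_{2\tau}}\Phi_k\Big(\frac{|z_k-\ell_\eta-a|}\tau\Big)dy\le C\tau^2 .$$
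The constants do not depend on $\tau$ or on the sequence. This is a contradiction if $C_0$ is large enough.
\end{proof}

We now fix $\tau\in(0,1/8)$ with $C_0\tau\le1/2$ and $2^p\le\tau^{-1/2}$. We set $\e_1=\min\{\e_0,1/(2C_0)\}$.

\begin{lem}\label{L:iter}
For every $\e\in(0,\e_1]$ there is $\delta(\e)>0$ with the following property. Let $B_r(x)$ be admissible and $\xi\in\M(x)$, and assume
\begin{equation}\label{small}
X(x,r,\xi)\le\e^2,\qquad r(1+|\xi|)^p\le\delta(\e).
\end{equation}
Then for every $\rho\in(0,r]$ there is $\xi_\rho\in\M(x)$ with
$$X(x,\rho,\xi_\rho)\le\tau^{-n}\e^2,\qquad(1+|\xi_\rho|)^p\le(r/\rho)^{1/2}(1+|\xi|)^p .$$
\end{lem}

\begin{proof}
We claim that, if $\delta(\e)$ is small, there is $\xi'\in\M(x)$ with $X(x,\tau r,\xi')\le\e^2$ and $1+|\xi'|\le2(1+|\xi|)$. Then \eqref{small} holds for $(\tau r,\xi')$. The lemma follows by iteration and by \eqref{incl}.

Suppose that the claim fails for $x_k,r_k,\xi_k$, with $r_k(1+|\xi_k|)^p\to0$. By \eqref{Xmu} we can apply Theorem~\ref{T:blow} with $t_k=1+|\xi_k|$. We may assume that $\xi_k/t_k\to\xi\in\M(H)$, and then $\kappa+|\xi|=1$. By \eqref{incl} and \eqref{XY}, $Y(\rho,\xi)\le\rho^{-n}\e^2$ for all $\rho<1$. So $Y(1,\xi)\le\e^2$.

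Lemma~\ref{L:sob} gives $\xi'\in\M(H)$ with $|\xi'-\xi|\le1/2$ and $Y(\tau,\xi')\le\e^2/2$. Choose $\xi_k'\in\M(x_k)$ converging to $\xi'$. By \eqref{XY}, the matrix $t_k\xi'_k$ has the required properties for large $k$, a contradiction.
\end{proof}

\begin{defn}\label{D:reg}
A point $x\in\Omb$ is \emph{regular} if there are a neighbourhood $U$ of $x$ and constants $r_0,L>0$ with the following property. For every admissible ball $B_\rho(y)$ with $y\in U$ and $\rho\le r_0$, there is $\xi\in\M(y)$ such that
$$X(y,\rho,\xi)\le\e_1^2,\qquad(1+|\xi|)^p\le L\rho^{-1/2}.$$
The other points of $\Omb$ form a closed set, denoted by $\Sigma_*$.
\end{defn}

\begin{thm}[Regularity criterion]\label{T:eps}
The set $\Sigma_*$ is exceptional for $u$. Moreover there are $\e_*,\delta_*>0$ such that $x$ is regular whenever
$$X(x,r,\xi)\le\e_*^2\quad\text{and}\quad r(1+|\xi|)^p\le\delta_*$$
for some admissible ball $B_r(x)$ and some $\xi\in\M(x)$.
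\end{thm}

\begin{proof}
A ball that meets $\partial\Om$ is contained in a boundary ball of twice the radius. So \eqref{Xmu} gives $\mu(B_\rho(y))\le C\rho^{n-1/2}$ for all small balls near a regular point. Since $J_u$ is rectifiable, it is $\hs$-negligible there. Hence $u$ is of class $W^{1,p}$ there. By \eqref{korn}, the mean distance of $u$ from an affine map on $B_\rho(y)$ is at most $C\rho^{1-1/(2p)}$. By Campanato's Theorem $u$ is continuous.

For the second statement, let
$$\e_2^2=\tau^n\e_1^2,\qquad\e_3^2=(\tau/2)^n\e_2^2,\qquad\e_*^2=2^{-n-1}\e_3^2,\qquad\delta_*=\min\{\delta(\e_2),\delta(\e_3)\}.$$
If $x\in\Om$, we apply \eqref{incl} and Lemma~\ref{L:iter}, with $\e=\e_2$, to the balls $B_{r/2}(y)$ with $|y-x|<r/2$.

Let now $x\in\partial\Om$. For $y\in\partial\Om$ close to $x$ there is $\xi_y\in\M(y)$ close to $\xi$. Then Lemma~\ref{L:iter} applies to $B_{r/2}(y)$ and $\xi_y$ with $\e=\e_3$. This settles the boundary balls.

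If $y\in\Om$ is close to $x$, let $y'\in\partial\Om$ be a nearest point and $d=|y-y'|$. Let $\xi_{2d}$ be the matrix just obtained for $B_{2d}(y')$. By \eqref{incl} we have $X(y,d,\xi_{2d})\le\e_2^2$. Also $d(1+|\xi_{2d}|)^p\le\delta_*$, and $d^{1/2}(1+|\xi_{2d}|)^p$ is bounded independently of $y$. We conclude by applying Lemma~\ref{L:iter} to $B_d(y)$ with $\e=\e_2$.
\end{proof}

\section{Proof of Theorems~\ref{T:convex} and~\ref{T:qc}}\label{S:dim}

An admissible ball is called \emph{$\delta$-light} if $\mu(B_r(x))\le\delta r^{n-1}$. This forces $r\le C\delta$. To a sequence of $\delta_k$-light balls with $\delta_k\to0$ we apply Theorem~\ref{T:blow} with
$$t_k^p=\mu(B_{r_k}(x_k))/|B_{r_k}|\ge1 .$$
Then $\|\D w\|_p^p\le|B_1|$, and for every $\rho<1$
\begin{equation}\label{Vconv}
t_k^{-p/2}V(\D u(x_k+r_k\,\cdot))=V_{1/t_k}(\D v_k)\to V_\kappa(\D w)\quad\text{in }L^2(B_\rho).
\end{equation}

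We first show that, around a point of $\Sigma_*$, the oscillation of the strain controls the energy.

\begin{lem}\label{L:osc}
For every $\eta>0$ there are $C_\eta,\delta>0$ with the following property. Let $x\in\Sigma_*$, let $B_r(x)$ be $\delta$-light, and let $e_1,\dots,e_d$ be orthonormal. Assume that $d=n$ if $x\in\Om$, and that $d=n-1$ and $|e_i\cdot\nu(x)|\le\delta$ if $x\in\partial\Om$. Then
$$\mu(B_{r/4}(x))\le\eta\,\mu(B_r(x))+\frac{C_\eta}r\sum_{i=1}^d\int_0^{r/4}\!\!\int_{B_{r/2}(x)}|\Delta_{se_i}V(\D u)|^2\,dy\,ds .$$
\end{lem}

\begin{proof}
Suppose that this fails with $C_\eta=k$ and $\delta=1/k$ for every $k$, and blow up. We may assume that the directions converge to $e_1,\dots,e_d$. These span $\R^n$ or $\partial H$, according to the type of the balls. By \eqref{Vconv} and the injectivity of $V_\kappa$,
$$\Delta_{se_i}\D w=0\quad\text{in }B_{1/2},\qquad0<s<1/4 .$$
If $H=\R^n$, then $\D w$ is constant in $B_{1/2}$.

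Let $H=\{y\cdot\nu>0\}$. In $B_{1/2}$ the function $\Delta_{se_i}w$ belongs to $\mathcal R$ and vanishes on a half-ball, so it is zero. Thus $w=W(y\cdot\nu)$ in $B_{1/2}$. Put $\psi(b)=h(\pi(b\otimes\nu))$. The Euler--Lagrange equation says that $\nabla\psi(W')$ is constant on $(0,1/2)$. By Step 3 of the proof of Theorem~\ref{T:blow}, $(h-cP)\circ\pi$ is rank-one convex. So $\psi$ is strictly convex, and $W'$ is constant on $(0,1/2)$.

In both cases $\D w=\xi\in\M(H)$ in $B_{1/2}\cap H$. We divide the inequality $\mu(B_{r_k/4}(x_k))>\eta\mu(B_{r_k}(x_k))$ by $r_k^nt_k^p$ and use \eqref{conv}. This gives $(\kappa^p+|\xi|^p)|B_{1/4}|\ge\eta|B_1|$, so $\kappa+|\xi|>0$.

Choose $\xi_k\in\M(x_k)$ converging to $\xi$. By \eqref{XY} we have $X(x_k,r_k/2,t_k\xi_k)\to0$. Also $r_k(1+t_k|\xi_k|)^p\to0$. By Theorem~\ref{T:eps} the point $x_k$ is regular for large $k$, a contradiction.
\end{proof}

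Next we show that the oscillation at a much smaller scale is a small part of the energy.

\begin{lem}\label{L:transl}
For $\vartheta,\delta>0$ and $\lambda\in(0,1/8)$ consider the following statement: for every $\delta$-light ball $B_r(x)$ and every $a\in\R^n$ with $|a|\le\lambda r$, and with $a\cdot\nu(x)=0$ if $x\in\partial\Om$,
\begin{equation}\label{transl}
\int_{B_{r/2}(x)}|\Delta_aV(\D u)|^2\,dy\le\vartheta\,\mu(B_r(x)).
\end{equation}
\begin{itemize}
\item[(a)] For every $\vartheta$ the statement holds with suitable $\lambda$ and $\delta$.
\item[(b)] If $(f6)$ holds, there is $C_1$ such that for every $\lambda$ the statement holds with $\vartheta=C_1\lambda^2$ and a suitable $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
If (a) fails, we blow up with $\lambda_k\to0$ and $\delta_k\to0$. Then \eqref{Vconv} and the continuity of translations in $L^2$ give a contradiction.

For (b) we blow up with $\lambda$ fixed. By \eqref{Vconv} it is enough to prove that every limit $w$ satisfies
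\begin{equation}\label{W22}
\int_{B_{1/2}}|\Delta_aV_\kappa(\D w)|^2\,dy\le C|a|^2\qquad\text{if }|a|\le1/8\text{ and }H+a=H,
\end{equation}
with $C$ independent of $w$. By (d) of Section~\ref{S:not} we may assume $\|w\|_{W^{1,p}(B_1)}\le C$. Then $\|\Delta_aw\|_{L^p(B_{3/4})}\le C|a|$.

Put $S=Dh(\D w)$, $Q=|\Delta_aV_\kappa(\D w)|$, and $W=\kappa+|\D w|+|\D w(\cdot+a)|$. By $(f2)$, $(f6)$, and \eqref{V},
$$\Delta_aS\cdot\Delta_a\D w\ge cQ^2,\qquad|\Delta_aS|\le CW^{(p-2)/2}Q,\qquad|\Delta_a\D w|\le CW^{(2-p)/2}Q .$$
Let $\chi\in C_c^\infty(B_{3/4})$ be a cut-off function equal to $1$ on $B_{1/2}$. The function $\chi^2\Delta_aw$ belongs to $W^{1,p}_0(B_{3/4}\cap H)$. We use it to test the equations for $w$ and $w(\cdot+a)$, and obtain
$$\|\chi Q\|_2^2\le C\Big|\int_H\Delta_aS\cdot\Psi\,dy\Big|,\qquad\Psi:=\chi\Delta_aw\otimes\nabla\chi .$$
If $p\ge2$, H\"older's inequality bounds the right-hand side by $C|a|\,\|\chi Q\|_2$. If $p<2$, we move the difference onto $\Psi$ and get the bound $C|a|\,\|S\|_{p/(p-1)}\|\nabla\Psi\|_p$. By Korn's and H\"older's inequalities,
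$$\|\nabla\Psi\|_p\le C\|\chi\Delta_a\D w\|_p+C|a|\le C\|\chi Q\|_2+C|a| .$$
In both cases $\|\chi Q\|_2\le C|a|$, which proves \eqref{W22}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:convex} and~\ref{T:qc}]
We take $\Sigma=\Sigma_*$, which is exceptional by Theorem~\ref{T:eps}.

\smallskip
\textit{Step 1: A recursive inequality.} Let $\eta,\vartheta,\lambda,\delta$ be such that the statements of Lemmas~\ref{L:osc} and~\ref{L:transl} hold. Let $S\subset\Sigma_*$ be contained either in $\Om$ or in $\partial\Om$. Assume that, for some $r_0>0$,
\begin{equation}\label{S}
B_r(x)\text{ is $\delta$-light for all }x\in S\text{ and all }r\le r_0 .
\end{equation}
Set $M(r)=\mu(S_r)$. Fix a small $R$ and let $\rho=\lambda R$.

Choose a maximal $R/4$-separated family $(x_i)$ in $S$, and a maximal $\rho/8$-separated family $(y_j)$ in $S$. The balls $B_R(x_i)$ have overlap at most $N=N(n)$, and so do the balls $B_\rho(y_j)$. The balls $B_{\rho/4}(y_j)$ cover $S_{\rho/8}$. Assign each $y_j$ to an $x_i$ with $|y_j-x_i|\le R/4$. Then $B_{\rho/2}(y_j)\subset B_{R/2}(x_i)$.

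For each $i$ fix an orthonormal basis of $\R^n$, or of the tangent space to $\partial\Om$ at $x_i$. If $R$ is small, the uniform continuity of $\nu$ allows us to use this basis in Lemma~\ref{L:osc} for all balls $B_\rho(y_j)$ assigned to $x_i$. We sum these inequalities, apply \eqref{transl} on $B_R(x_i)$, and sum over $i$. The result is
\begin{equation}\label{rec}
M(\rho/8)\le N\eta\,M(\rho)+nN^2C_\eta\,\vartheta\,M(\rho/\lambda)\qquad\text{for all small }\rho .
\end{equation}

\smallskip
\textit{Step 2: Choice of the parameters.} Fix $\eta=1/(128N)$ and put $C_2=nN^2C_\eta$. We want $s\in(0,2)$ such that
\begin{equation}\label{s}
C_2\,\vartheta\,(8/\lambda)^s\le1/2 .
\end{equation}
Under $(f1)$--$(f5)$ we take $\vartheta=1/(4C_2)$, then $\lambda$ from Lemma~\ref{L:transl}(a), and then $s>0$ small. Under $(f6)$ we may prescribe any $s<2$, and take $\vartheta=C_1\lambda^2$ with $\lambda$ small. These choices determine $\delta$, and they do not depend on $S$.

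Let $\psi(r)=r^{-s}M(r)$. By \eqref{rec} and \eqref{s} there is $r_1>0$ such that
$$\psi(r)\le\tfrac12\psi(8r)+\tfrac12\psi(8r/\lambda)\qquad\text{for }r\le r_1 .$$
By induction, $\psi$ is bounded on $(0,r_1]$ by its supremum on $[r_1,8r_1/\lambda]$. Since $\mu$ dominates the Lebesgue measure, we get $|S_r|\le Cr^s$ for small $r$. Therefore $\dim S\le n-s$.

\smallskip
\textit{Step 3: Conclusion.} Let $\Sigma_0$ be the set of points of $\Sigma_*$ that satisfy \eqref{zero}. It is a countable union of sets $S$ as in Step 1. Hence $\dim\Sigma_0<n$, and $\dim\Sigma_0\le n-2$ under $(f6)$. Since $|\D u|^p\in L^1$ and $\hs(J_u)<\infty$, condition \eqref{zero} holds at $\hs$-a.e.\ point outside $J_u$ \cite[Section 2.9]{AFP}. So $\Sigma_*\subset J_u\cup\Sigma_0$ up to an $\hs$-negligible set, and both theorems follow.
\end{proof}

\section{Proof of Theorems~\ref{T:hold} and~\ref{T:sob}}\label{S:hold}

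\begin{proof}[Proof of Theorem~\ref{T:hold}]
The reduction to $u_0=0$ keeps the data $\alpha$-H\"older. Let $\beta=\alpha/3$. Let $x$ be a regular point such that either $x\in\Om$ or $\partial\Om$ is flat near $x$. We show that $\D u\in C^{0,\beta}$ near $x$ in $\Omb$.

In a neighbourhood $U$ of $x$ the function $u$ is of class $W^{1,p}$, and it minimises the volume integral under Sobolev variations. Let $B_r(y)\subset U$ be admissible, let $\xi\in\M(y)$, and assume $X(y,r,\xi)\le\e^2\le\e_1^2$. We freeze the integrand at $y$. Only competitors $v$ with smaller frozen energy matter, and by $(f1)$ these satisfy $\int_{B_r(y)}|\D v|^p\le C\mu(B_r(y))$. So, by \eqref{Xmu}, the function $u(y+r\,\cdot)/r$ is a $Cr^\alpha(1+|\xi|)^p$-minimiser of $f(y,\cdot)$ in $H(y)$.

Hence there is $C_3$ such that Lemma~\ref{L:sob} applies, with $\kappa=1$, if $\e\ge C_3r^\beta$. It gives $\xi'\in\M(y)$ with
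$$X(y,\tau r,\xi')\le(\tau^\beta\e)^2,\qquad1+|\xi'|\le(1+C_0\e)(1+|\xi|).$$
The assumptions now hold for $(\tau r,\xi',\tau^\beta\e)$. By iteration, for all $\rho\le r$ there is $\xi_\rho\in\M(y)$ with
\begin{equation}\label{camp}
X(y,\rho,\xi_\rho)\le C\e^2(\rho/r)^{2\beta},\qquad|\xi_\rho|\le C(1+|\xi|).
\end{equation}

By Definition~\ref{D:reg} we may start with $\e=\e_1$ and one fixed small $r$. This is possible for all $y$ near $x$ if $x\in\Om$, and for all $y\in\partial\Om$ near $x$ otherwise. In the second case, let $y\in\Om$ be near $x$, at distance $d$ from the boundary. We use \eqref{camp} at the nearest boundary point and \eqref{incl}, and start again from $B_d(y)$ with $\e=Cd^\beta$.

Thus $X(y,\rho,\xi_\rho)\le C\rho^{2\beta}$ and $|\xi_\rho|\le C$ for all small admissible balls near $x$. Since $s\le\lambda+C\Phi(s)/\lambda$ for $0<\lambda\le1$, the mean oscillation of $\D u$ on $B_\rho(y)\cap\Om$ is at most $C\rho^\beta$. By Campanato's Theorem, $\D u\in C^{0,\beta}$.

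In case (S) we take $\Sigma=\Sigma_*$. The identity $\Delta u=2\operatorname{div}\D u-\nabla\operatorname{tr}\D u$ and the Schauder estimates give $u\in C^{1,\beta}_{\rm loc}(\Om\setminus\Sigma_*)$.

In case (G), let $\Sigma$ be the smallest exceptional set outside which $u$ is $C^{1,\beta}_{\rm loc}$ in $\Omb$. Then $\Sigma\cap\Om\subset\Sigma_*$. We cover $\partial\Om$ by finitely many open pieces, each flattened by a $C^{1,\alpha}$ diffeomorphism of $\R^n$. Each transformed problem satisfies our hypotheses, and \eqref{zero} is invariant. On the flat piece, the image of $\Sigma$ lies in the set $\Sigma_*$ of that problem. So $\Sigma$ satisfies the estimates of Section~\ref{S:dim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sob}]
We reduce to $u_0=0$ and extend $u$ by zero. Then Theorem~\ref{T:blow} holds with the assumption $\delta_k\to0$ replaced by $r_k\to0$. Indeed, we take $z_k=v_k$ in Step 1, and the competitors of Step 2 have no jumps.

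In Sections~\ref{S:eps} and~\ref{S:dim}, the smallness of $r(1+|\xi|)^p$ and of $r^{1-n}\mu(B_r(x))$ served only to apply Theorem~\ref{T:blow}. So all statements there hold with these conditions replaced by the smallness of $r$. Condition \eqref{S} is then satisfied by $\Sigma_*\cap\partial\Om$ and by every compact subset of $\Sigma_*\cap\Om$. Hence $\dim\Sigma_*<n$, and $\dim\Sigma_*\le n-2$ under $(f6)$. The proof of Theorem~\ref{T:hold} applies without change.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

If there are no cracks and $f$ does not depend on $x$, balls can be weighted by their oscillation instead of their energy. Condition $(f3)$ is then unnecessary. For $p=2$ the hypotheses below are exactly those of \cite{Ev}. The idea of combining the Caccioppoli inequality with a Dorronsoro-type estimate is due to \cite{KM2}.

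\begin{thmA}
In case (G), let $p\ge2$ and let $f=f(\xi)$ be of class $C^2$ and satisfy $(f2)$ and $(f5)$. There is $s=s(n,m,p,c_1,c_2)>0$ such that every local minimiser $u\in W^{1,p}_{\rm loc}(\Om,\R^m)$ of $\int f(\nabla u)\,dx$ is $C^1$ outside a relatively closed set of dimension at most $n-s$.
\end{thmA}

\begin{proof}
Let $O(B)=\min_\xi\int_B|V(\nabla u)-V(\xi)|^2\,dx$. For $p\ge2$, inequality \eqref{cacc} uses only $(f2)$ and $(f5)$. With \eqref{V} it gives, for every affine map $\ell$,
\begin{equation}\label{A1}
O(B_r(x))\le C\int_{B_{2r}(x)}\Big((1+|\nabla\ell|)^{p-2}\frac{|u-\ell|^2}{r^2}+\frac{|u-\ell|^p}{r^p}\Big)dy .
\end{equation}

\textit{Step 1: One change of scale.} After rescaling, let $B_1\subset\subset\Om$. Let $\xi$ be optimal for $O(B_1)$ and put $t=1+|\xi|$. Let $v$ be an extension to $\R^n$ of $u-\ell_\xi$ minus its mean on $B_1$, with
$$t^{p-2}\|v\|^2_{W^{1,2}}+\|v\|^p_{W^{1,p}}\le C\,O(B_1).$$
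Let $\ell_{x,r}$ be the $L^2(B_{2r}(x))$ projection of $v$ onto the affine maps, and set
$$b_q(r)^q=r^{-n-q}\int_{\R^n}\int_{B_{2r}(x)}|v-\ell_{x,r}|^q\,dy\,dx .$$
For $q\ge2$ we have $\int_0^1b_q(r)^q\,dr/r\le C\|v\|^q_{W^{1,q}}$. This is the embedding $W^{1,q}\subset B^1_{q,q}$, written in terms of oscillations \cite[Section 3.5.1]{Tri}. Given a small $\lambda>0$, there is therefore $r\in(2\lambda,1/4)$ with
$$t^{p-2}b_2(r)^2+b_p(r)^p\le C\,O(B_1)/|\log\lambda| .$$
Moreover $\int|\nabla\ell_{x,r}|^p\,dx\le C\|\nabla v\|_p^p$. So \eqref{A1} and H\"older's inequality yield
$$\int_{B_{1/2}}r^{-n}O(B_r(y))\,dy\le C\big(t^{p-2}b_2^2+\|\nabla v\|_p^{p-2}b_p^2+b_p^p\big)\le C|\log\lambda|^{-2/p}\,O(B_1).$$
Since $\lambda\le r/2$, we also have $\int_{B_{r/2}(y)}\lambda^{-n}O(B_\lambda(x))\,dx\le C\,O(B_r(y))$. Integrating over $y\in B_{1/2}$ we obtain
\begin{equation}\label{A2}
\int_{B_{1/4}}\lambda^{-n}O(B_\lambda(x))\,dx\le C|\log\lambda|^{-2/p}\,O(B_1).
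\end{equation}

\textit{Step 2: Iteration.} Put $\Theta(A,R)=\int_AR^{-n}O(B_R(x))\,dx$. We rescale \eqref{A2} to $B_R(x_0)$ and integrate over $x_0\in A_R$. For a fixed small $\lambda$ this gives
$$\Theta(A,\lambda R)\le\tfrac12\,\Theta(A_R,R)$$
whenever $A\subset\subset\Om$ is open and $A_{2R}\subset\subset\Om$. Define $s$ by $\lambda^s=1/2$, and let $R_j=\lambda^j$. By iteration, $\Theta(A,R_j)\le C_AR_j^s$ for all large $j$.

Fix $s'\in(0,s)$. By the last bound, applied to a slightly larger set, the points $x\in A$ with $O(B_{R_j/2}(x))>R_j^{n+s-s'}$ can be covered by $CR_j^{s'-n}$ balls of radius $R_j$. Hence the points for which this happens infinitely often form a set of dimension at most $n-s'$.

At every other point of $A$ the averages of $V(\nabla u)$ converge to some $V(\xi)$, and $r^{-n}\int_{B_r(x)}|\nabla u-\xi|^p\,dy\to0$. By Evans' criterion \cite{Ev}, $u$ is $C^1$ near each such point. It remains to let $s'\to s$.
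\end{proof}

\begin{thebibliography}{99}

\bibitem{AFF} E. Acerbi, I. Fonseca, N. Fusco, Regularity results for equilibria in a variational model for fracture, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997).

\bibitem{AF} E. Acerbi, N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 86 (1984).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set, \emph{Math. Ann.} 383 (2022).

\bibitem{CDSZ} F. Cagnetti, G. Dal Maso, L. Scardia, C.\,I. Zeppieri, $\Gamma$-convergence of free-discontinuity problems, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019); arXiv:1712.07093.

\bibitem{CL} M. Carriero, A. Leaci, Existence theorem for a Dirichlet problem with free discontinuity set, \emph{Nonlinear Anal.} 15 (1990).

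\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, \emph{J. Math. Pures Appl.} 128 (2019).

\bibitem{CC1} A. Chambolle, V. Crismale, Existence of strong solutions to the Dirichlet problem for the Griffith energy, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{CC2} A. Chambolle, V. Crismale, Equilibrium configurations for nonhomogeneous linearly elastic materials with surface discontinuities, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24 (2023).

\bibitem{CFI1} S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

\bibitem{CFI2} S. Conti, M. Focardi, F. Iurlano, A note on the Hausdorff dimension of the singular set of solutions to elasticity type systems, \emph{Commun. Contemp. Math.} 21 (2019).

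\bibitem{DM} G. Dal Maso, Generalised functions of bounded deformation, \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem{DFT} G. Dal Maso, G.\,A. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 176 (2005).

\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989).

\bibitem{DKM} F. Duzaar, J. Kristensen, G. Mingione, The existence of regular boundary points for non-linear elliptic systems, \emph{J. Reine Angew. Math.} 602 (2007).

\bibitem{Ev} L.\,C. Evans, Quasiconvexity and partial regularity in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 95 (1986).

\bibitem{EG} L.\,C. Evans, R.\,F. Gariepy, Blowup, compactness and partial regularity in the calculus of variations, \emph{Indiana Univ. Math. J.} 36 (1987).

\bibitem{FF} I. Fonseca, N. Fusco, Regularity results for anisotropic image segmentation models, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997).

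\bibitem{FMP} I. Fonseca, S. M\"uller, P. Pedregal, Analysis of concentration and oscillation effects generated by gradients, \emph{SIAM J. Math. Anal.} 29 (1998).

\bibitem{FM} M. Foss, G. Mingione, Partial continuity for elliptic problems, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 25 (2008).

\bibitem{Fri} M. Friedrich, A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{KM1} J. Kristensen, G. Mingione, The singular set of minima of integral functionals, \emph{Arch. Ration. Mech. Anal.} 180 (2006).

\bibitem{KM2} J. Kristensen, G. Mingione, The singular set of Lipschitzian minima of multiple integrals, \emph{Arch. Ration. Mech. Anal.} 184 (2007).

\bibitem{KM3} J. Kristensen, G. Mingione, Boundary regularity in variational problems, \emph{Arch. Ration. Mech. Anal.} 198 (2010).

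\bibitem{Lab} C. Labourie, Uniform rectifiability of brittle fractures in linear elasticity, arXiv:2602.20381 (2026).

\bibitem{Lar} C.\,J. Larsen, On the representation of effective energy densities, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000).

\bibitem{Min} G. Mingione, The singular set of solutions to non-differentiable elliptic systems, \emph{Arch. Ration. Mech. Anal.} 166 (2003).

\bibitem{Res} Yu.\,G. Reshetnyak, Estimates for certain differential operators with finite-dimensional kernel, \emph{Siberian Math. J.} 11 (1970).

\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002).

\bibitem{Tri} H. Triebel, \emph{Theory of Function Spaces II}, Birkh\"auser, 1992.

\end{thebibliography}

\end{document}
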